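\documentclass{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{{\overline{\QQ}}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The arithmetic of curves on Kummer surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

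\begin{abstract}
Given a Kummer surface over a number field, spanning a projective space of dimension at least $16$ and containing no line over the base field, we prove that $100\%$ of its hyperplane sections have no rational point. The result is unconditional and allows the rational points to be dense on the surface. For sections of degree at least $3$ of a Kummer quartic over $\QQ$, we give an asymptotic formula for the number of sections that do have a rational point. If the quartic has smooth points everywhere locally, then a positive proportion of these curves are locally soluble, and almost all of those violate the Hasse principle. We also show that, among the plane quartics $Q_1Q_3=Q_2^2$ given by quadratic forms of height at most $T$, a proportion $\gg 1/\log T$ violate the Hasse principle.
\end{abstract}
\maketitle

\section{Introduction}

In this article, we determine how often a curve on a Kummer surface has a rational point. Our starting point is Bruin's study \cite{bruin} of the smooth plane quartics
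\begin{equation}\label{eq:quartic}
C_Q:\quad Q_1(u,v,w)Q_3(u,v,w)=Q_2(u,v,w)^2,
\end{equation}
where $Q=(Q_1,Q_2,Q_3)$ is a triple of quadratic forms. A rational point of $C_Q$ lifts to one of the unramified double covers
\begin{equation}\label{eq:cover}
D_{Q,\delta}:\quad Q_1=\delta r^2,\quad Q_2=\delta rs,\quad Q_3=\delta s^2,
\end{equation}
and these map to quadratic twists of an Abelian surface $A$, the Prym variety. Geometrically, $C_Q$ is a plane section of the Kummer surface $A/\langle-1\rangle$ (see \cite{verra}). Bruin uses the Mordell-Weil groups of the twists to find the rational points on individual curves and to produce counterexamples to the Hasse principle.

Such counterexamples are expected to be the rule. Poonen and Voloch \cite{poonenvoloch} conjecture that $100\%$ of the plane curves of any fixed degree at least $4$ have no rational point, although a positive proportion have points everywhere locally. The same is expected for other large families of curves of genus at least $2$ (see \cite{stoll}). The best known unconditional results concern hyperelliptic curves. Bhargava \cite{bhargava:hyp} shows that the proportion of curves with a rational point tends to $0$ as the genus grows, and Poonen and Stoll \cite{poonenstoll} prove an analogue for curves with a marked Weierstrass point. Both proofs use averages of Selmer sets or groups, and in any fixed genus they leave a positive proportion of the curves undecided. For plane quartics there is computational evidence in \cite{bruinlewis} and \cite{bruincreutz}. Rational points in pencils of curves on an Abelian surface are considered in \cite{corvajazannier}.

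We prove the expected statement in full for all sufficiently large linear systems on a Kummer surface. By a \emph{Kummer surface} over a number field $K$ we mean a surface $\sK$ over $K$ that is isomorphic over $\Qbar$ to $A/\langle-1\rangle$ for some Abelian surface $A$. It has $16$ nodes and its minimal resolution is a K3 surface. Suppose that $\sK\subset\PP^{N-1}$. We identify $\ell\in K^N$ with a linear form and put
$$C_\ell=\sK\cap\{\ell=0\}.$$
We write $\|\ell\|$ for the largest absolute value of a conjugate of a coefficient of $\ell$. If $d=[K:\QQ]$, then there are $\asymp T^{dN}$ forms $\ell\in\sO_K^N$ with $\|\ell\|\leq T$.

\begin{theorem}\label{thm:density}
Let $\sK\subset\PP^{N-1}$ be a Kummer surface over a number field $K$ of degree $d$. Suppose that $N\geq17$, that $\sK$ lies in no hyperplane and that $\sK$ contains no line defined over $K$. Then
$$\#\{\ell\in\sO_K^N:\|\ell\|\leq T,\ C_\ell(K)\neq\emptyset\}\ll T^{d(N-1/2)}\log T.$$
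In particular, $100\%$ of the hyperplane sections of $\sK$ have no rational point.
\end{theorem}

The condition on lines is necessary, because a line over $K$ has a rational point on every hyperplane. For a complete linear system the sections have genus $N-1$, so the theorem covers the very ample systems of genus at least $16$. There is no assumption on Mordell-Weil ranks, on Tate-Shafarevich groups or on the Galois action on the nodes, and $\sK(K)$ may well be Zariski dense.

For the classical quartic model we can say exactly how many sections are soluble. A \emph{Kummer quartic} is a surface in $\PP^3$ that over $\Qbar$ is the image of the Jacobian of a genus $2$ curve under $|2\Theta|$. The forms of degree $m$ embed it in $\PP^{N-1}$ with $N=2m^2+2$, and the curves $C_\ell$ are then its intersections with surfaces of degree $m$. For $x\in\PP^{n-1}(\QQ)$ we write $H(x)$ for the Euclidean length of a primitive integral vector representing $x$, and $x^\perp\subset\RR^n$ for the orthogonal complement of that vector.

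\begin{theorem}\label{thm:asymp}
Let $\sK$ be a Kummer quartic over $\QQ$, embedded in $\PP^{N-1}$ by a basis of the forms of degree $m\geq3$ on $\sK$. There is $\theta>0$ such that
$$\#\{\ell\in\ZZ^N:\|\ell\|\leq T,\ C_\ell(\QQ)\neq\emptyset\}=c_\sK T^{N-1}+O(T^{N-1-\theta}),$$
where $c_\sK$ is given by the convergent series
$$c_\sK=\sum_{x\in\sK(\QQ)}\frac{\vol_{N-1}(x^\perp\cap[-1,1]^N)}{H(x)}.$$
\end{theorem}

\begin{corollary}\label{cor:hasse}
In the situation of Theorem~\ref{thm:asymp}, suppose that $\sK$ has a smooth point over every completion of $\QQ$. Then a positive proportion of the curves $C_\ell$ are smooth and have points everywhere locally, and $100\%$ of those violate the Hasse principle.
\end{corollary}

The hypothesis holds, for instance, for the Kummer quartic attached to any genus $2$ curve over $\QQ$.

The difficulty lies with points of very large height. As in \cite{bruin}, we lift the rational points of $C_\ell$ to quadratic twists of $A$. Infinitely many twists occur as $\ell$ varies. However, the twists needed for a given $\ell$ are controlled by the $16$ values of $\ell$ at the nodes, and if $N>16$ then many forms share these values. Inside one twist, we apply the inequalities of Vojta and Mumford to points that lie on \emph{different} curves. The outcome is Proposition~\ref{prop:key}: the sections of height at most $T$ with given values at the nodes, if we leave out the degenerate ones, have only $T^{o(1)}$ rational points between them.

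For $m=1,2$ the values at the nodes determine the form, and we do not prove Theorem~\ref{thm:asymp} in those cases. We also do not settle the conjecture of Poonen and Voloch for plane curves, and we do not show that the Brauer-Manin obstruction accounts for the examples in Corollary~\ref{cor:hasse}. For the quartics \eqref{eq:quartic} we can still vary the curve while keeping the set of possible twists fixed, provided that we let the Kummer surface move. This gives a result that falls short of a positive proportion by one logarithm.

\begin{theorem}\label{thm:quartics}
For large $T$, there are $\gg T^{18}/\log T$ triples $Q\in\ZZ^{18}$ of ternary quadratic forms with $\|Q\|\leq T$ such that $C_Q$ is smooth and has points everywhere locally, while none of the covers $D_{Q,\delta}$, for $\delta\in\QQ^*$, has points everywhere locally. These curves $C_Q$ violate the Hasse principle.
\end{theorem}

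\section{Preliminaries}

Implied constants may depend on the surface, its embedding and the auxiliary choices made below. They do not depend on $T$ or on $\ell$.

\subsection{Sections of a Kummer surface}

Let $\sK\subset\PP^{N-1}$ be a Kummer surface over $K$ that lies in no hyperplane. Note that $N\geq4$. We fix a finite extension $L$ of $K$ over which $A$, the quotient map $k:A\to\sK$ and all points of $A[2]$ are defined. The nodes of $\sK$ are the points of $k(A[2])$. We represent them by vectors $n_1,\ldots,n_{16}\in\sO_L^N$. The line bundle $\sL=k^*\sO(1)$ is ample and symmetric, so the group $G$ of points of $A(\Qbar)$ whose translations preserve the class of $\sL$ is finite.

\begin{definition}
A linear form $\ell$ over $\Qbar$ is \emph{good} if it vanishes at no node and $C_\ell$ is smooth. For such a form we write $D_\ell=k^{-1}(C_\ell)$.
\end{definition}

By Bertini's Theorem, the good forms make up a non-empty Zariski open set. If $\ell$ is good, then $D_\ell\to C_\ell$ is an unramified double cover, so $D_\ell$ is smooth. It is an ample divisor on $A$, so it is connected, and its genus $1+D_\ell^2/2$ is at least $2$.

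\subsection{Heights}

We write $h$ for the absolute logarithmic height on projective space. The canonical height attached to $\sL$ is denoted by $|P|^2=\langle P,P\rangle$, so that $|P|^2=h(k(P))+O(1)$. We use the same notation on other Abelian varieties equipped with an ample symmetric line bundle.

\begin{lemma}\label{lemma:finite}
Let $\varphi:W\to Z$ be a morphism with finite fibres between locally closed subsets of projective spaces over $\Qbar$. Then $h(w)\ll h(\varphi(w))+1$ for $w\in W(\Qbar)$.
\end{lemma}

\begin{proof}
An irreducible component of $W$ has the same dimension as the closure of its image. By \cite[Theorem~1]{silverman:height}, the inequality therefore holds on a dense open subset of that component. The lemma follows by induction on $\dim W$.
\end{proof}

We need the following form of the inequality of Vojta and Faltings.

\begin{theorem}[R\'emond {\cite[Th\'eor\`eme 1.1]{remond}}]\label{thm:remond}
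Let $Z$ be an irreducible closed subvariety of dimension $n$ of an Abelian variety over $\Qbar$ equipped with an ample symmetric line bundle. There are constants $c_1,c_2,c_3>1$ with the following property. If $z_0,\ldots,z_n\in Z(\Qbar)$ satisfy $|z_0|^2\geq c_3$ and
$$\langle z_i,z_{i+1}\rangle\geq(1-1/c_1)|z_i||z_{i+1}|,\qquad |z_{i+1}|\geq c_2|z_i|\qquad(0\leq i<n),$$
then some $z_i$ lies on a translate of a non-zero Abelian subvariety contained in $Z$.
\end{theorem}

\subsection{Counting integral points}

An affine subspace of $\RR^n$ of dimension $e$ contains at most $(2T+1)^e$ points of $\ZZ^n\cap[-T,T]^n$. We use this without further comment. We also use the following three estimates.

\begin{lemma}\label{lemma:count}
Let $T\geq2$.
\begin{itemize}
\item[(i)] Let $n\geq2$, let $y\in\ZZ^n$ be primitive and let $b\in\ZZ$. The set $\Pi=\{v\in[-T,T]^n:v\cdot y=b\}$ contains $\vol_{n-1}(\Pi)/H(y)+O_n(T^{n-2})$ integral points.
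\item[(ii)] An irreducible affine variety of dimension $n$ and degree $e$ has $O_\eps(T^{n-1+1/e+\eps})$ integral points with coordinates in $[-T,T]$.
\item[(iii)] A thin subset of $K^n$ contains $O(T^{d(n-1/2)}\log T)$ points $v\in\sO_K^n$ with $\|v\|\leq T$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the usual count of lattice points in a convex set. The lattice $y^\perp\cap\ZZ^n$ has determinant $H(y)$, and the error is uniform because its successive minima are at least $1$. Part (ii) is due to Pila \cite{pila}. Part (iii) is Cohen's theorem (see \cite[\S13.1]{serre}).
\end{proof}

\section{Points of large height on varying curves}

We bound the number of large points of a finitely generated group that lie on the union of all curves $D_\ell$ of small height. We begin with a version of Mumford's gap principle \cite{mumford} for two curves.

\begin{lemma}\label{lemma:mumford}
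There is a constant $c_0\geq1$ such that, for all good $\ell,\ell'$ and all $P\in D_\ell(\Qbar)$ and $P'\in D_{\ell'}(\Qbar)$ with $P-P'\notin G$, we have
$$|P|^2\leq c_0\bigl(|P-P'|^2+h(\ell)+h(\ell')+1\bigr).$$
\end{lemma}

\begin{proof}
The quadruples $(P,P',\ell,\ell')$ in the statement form a locally closed subset of $A\times A\times\PP^{N-1}\times\PP^{N-1}$. Consider the map that sends such a quadruple to $(P-P',\ell,\ell')$. Its fibre over $(a,\ell,\ell')$ is $D_\ell\cap(D_{\ell'}+a)$. Since $a\notin G$, these two irreducible curves are not linearly equivalent. Hence they are distinct and the fibre is finite. Now apply Lemma~\ref{lemma:finite}.
\end{proof}

For Vojta's inequality we place all the curves in one fixed subvariety of a larger Abelian variety. The points we obtain there do not lie in a group of bounded rank, but they are close in angle to one. The use of Vojta's method for such points goes back to work of Evertse \cite{evertse} and R\'emond. An inequality for points on different varieties is also given by Dill \cite{dill}, following Ange.

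Choose a simple Abelian variety $B$ over $\Qbar$ of dimension $N-1$ (see \cite{zarhin} for examples), together with an ample symmetric line bundle. By Noether normalisation, there is a finite surjective morphism $\psi$ from $B$ to the space $\widehat{\PP}^{N-1}$ of hyperplanes. Put
$$Z=\{(P,b)\in A\times B: k(P)\mbox{ lies on the hyperplane }\psi(b)\}.$$
This is a divisor, so its irreducible components have dimension $N$. We give $A\times B$ the product polarisation, so that $|(P,b)|^2=|P|^2+|b|^2$.

\begin{lemma}\label{lemma:coset}
If $(P,b)\in Z(\Qbar)$ and $\psi(b)$ is good, then no translate of a non-zero Abelian subvariety passes through $(P,b)$ and is contained in $Z$.
\end{lemma}

\begin{proof}
Since $B$ is simple and of dimension at least $3$, it has no isogeny factor in common with $A$. An Abelian subvariety of $A\times B$ is therefore of the form $A'\times B$ or $A'\times0$. In the first case, $k(P)$ would lie on every hyperplane. In the second case, $P+A'$ would be contained in $D_{\psi(b)}$, which is a smooth irreducible curve of genus at least $2$. This forces $A'=0$.
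\end{proof}

\begin{prop}\label{prop:large}
There is a constant $c_4>1$ with the following property. Let $t\geq1$ and let $\Gamma\subset A(\Qbar)$ be a finitely generated group of rank $r$. Then there are at most $c_4^{r+1}$ points $P\in\Gamma$ with $|P|^2\geq c_4t$ that lie on $D_\ell$ for some good $\ell$ with $h(\ell)\leq t$.
\end{prop}

\begin{proof}
Take $c_1,c_2,c_3$ so that Theorem~\ref{thm:remond} holds for every component of $Z$, and put
$$\eps=\min\bigl(1/(3c_1),\,1/(10c_0)\bigr).$$
For each point $P$ to be counted, choose a suitable $\ell$ and a point $b\in B(\Qbar)$ with $\psi(b)=\ell$, and put $z_P=(P,b)\in Z(\Qbar)$. Lemma~\ref{lemma:finite} gives $|b|^2\ll t$. By taking $c_4$ large, we can ensure that
$$|b|^2\leq\eps|P|^2,\qquad |P|^2\geq c_3,\qquad |P|^2>6c_0t.$$

The Euclidean space $\Gamma\otimes\RR$ can be covered by $\exp(O(r))$ cones such that any two vectors $v,w$ in one cone satisfy $\langle v,w\rangle\geq(1-\eps)|v||w|$. We divide the points $P$ into classes according to a cone containing $P$ and a component of $Z$ containing $z_P$. It suffices to bound the size of a class by a constant that does not depend on $c_4$.

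For $P,P'$ in one class, the Cauchy-Schwarz inequality on $B$ gives
$$\langle z_P,z_{P'}\rangle\geq(1-2\eps)|P||P'|\geq\frac{1-2\eps}{1+\eps}|z_P||z_{P'}|\geq(1-1/c_1)|z_P||z_{P'}|.$$
We also have $|P|\leq|z_P|\leq2|P|$. By Theorem~\ref{thm:remond} and Lemma~\ref{lemma:coset}, the class contains no sequence $P_0,\ldots,P_N$ with $|P_{i+1}|\geq2c_2|P_i|$ for all $i$. Choosing points greedily in order of increasing height, we see that the values $|P|$ lie in at most $N$ intervals of the form $[\rho,2c_2\rho]$. Hence they lie in a bounded number of intervals of the form $[\rho,(1+\eps)\rho]$.

Now suppose that $P,P'$ are in one class and that $|P|\leq|P'|\leq(1+\eps)|P|$. Then
$$|P-P'|^2\leq(|P'|-|P|)^2+2\eps|P||P'|\leq5\eps|P|^2.$$
If $P-P'\notin G$, then Lemma~\ref{lemma:mumford} gives $|P|^2\leq\frac12|P|^2+3c_0t$, which we have excluded. Thus each of the short intervals accounts for at most $\#G$ points of the class.
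\end{proof}

\section{Sections with prescribed values at the nodes}

We fix a finite set $S$ of places of $L$, containing the archimedean places and those above $2$. We take it so large that $A$ extends to an Abelian scheme over the ring $\sO_S$ of $S$-integers, that $k$ extends to a morphism from this scheme to $\PP^{N-1}_{\sO_S}$, and that the coordinates of each $n_i$ generate the unit ideal of $\sO_S$.

For a finite set $\Sigma$ of primes outside $S$, we write $L(S\cup\Sigma,2)$ for the group of classes in $L^*/L^{*2}$ that have even valuation at all primes outside $S\cup\Sigma$. Its order is $O(2^{\#\Sigma})$. There are at most $[L:\QQ]$ primes above each rational prime, so for $u\geq3$ we have
\begin{equation}\label{eq:omega}
\sum_{\fp\in\Sigma}\log\Nm\fp\ll u\quad\Longrightarrow\quad 1+\#\Sigma\ll \frac{u}{\log u}.
\end{equation}

Let $M/L$ be an extension of degree at most $2$. If $M=L$, we put $\Gamma_M=A(L)$. Otherwise we let $\sigma$ be the conjugation of $M$ over $L$ and put
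$$\Gamma_M=\{P\in A(M):\sigma P=-P\}.$$
This is the Mordell-Weil group over $L$ of the quadratic twist of $A$ by $M$. In both cases $k(\Gamma_M)\subset\sK(L)$. Conversely, if $k(P)\in\sK(L)$, then $\{P,-P\}$ is Galois-stable, so $P\in\Gamma_M$ for $M=L(P)$. We write $\Sigma_M$ for the set of primes outside $S$ that ramify in $M$, and we put
$$u_M=3+\sum_{\fp\in\Sigma_M}\log\Nm\fp.$$
The next lemma collects standard properties of quadratic twists. For (iii), compare \cite{silverman:lower}.

\begin{lemma}\label{lemma:twist}
The following hold uniformly in $M$.
\begin{itemize}
\item[(i)] If $P\in\Gamma_M$ and $\fp\in\Sigma_M$, then $k(P)$ is congruent to a node modulo $\fp$.
\item[(ii)] The group $\Gamma_M$ has rank $O(1+\#\Sigma_M)$ and its torsion subgroup has bounded order.
\item[(iii)] If $P\in\Gamma_M$ has infinite order, then $|P|^2\gg u_M$.
\end{itemize}
\end{lemma}

\begin{proof}
(i): The conjugation $\sigma$ acts trivially on the residue field of the prime of $M$ above $\fp$. Since $\sigma P=-P$, the reduction of $P$ is killed by $2$. The residue characteristic is odd, so $P$ has the same reduction as a point of $A[2]$. Now apply $k$.

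\medskip\noindent
(ii): The twist has good reduction outside $S\cup\Sigma_M$ and all its $2$-torsion is defined over $L$. Hence $2$-descent embeds $\Gamma_M/2\Gamma_M$ in $L(S\cup\Sigma_M,2)^4$. By Northcott's Theorem, $A$ has only finitely many torsion points of degree at most $2$ over $L$.

\medskip\noindent
(iii): The point $x=k(P)$ is not a node. For each $i$, the matrix with rows $x$ and $n_i$ therefore has a non-zero $2\times2$ minor. The product formula for this minor gives
$$\sum_{\fp\notin S,\ x\equiv n_i\bmod\fp}\log\Nm\fp\leq[L:\QQ]\bigl(h(x)+h(n_i)+\log2\bigr).$$
Summing over $i$ and using (i), we find $u_M\ll|P|^2+1$. By Northcott's Theorem again, $|P|^2\gg1$.
\end{proof}

For $a=(a_1,\ldots,a_{16})\in\sO_L^{16}$, we define
$$\sX(a,T)=\bigcup_\ell C_\ell(K),$$
where $\ell$ runs through the good forms in $\sO_K^N$ with $\|\ell\|\leq T$ and $\ell(n_i)=a_i$ for all $i$.

\begin{prop}\label{prop:key}
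For $T\geq e^3$ we have, uniformly in $a$,
$$\#\sX(a,T)\leq\exp\left(O\left(\frac{\log T}{\log\log T}\right)\right).$$
\end{prop}

\begin{proof}
Put $t=\log T$. We can assume that there is a form $\ell$ as in the definition. Then the $a_i$ are non-zero and their conjugates are $O(T)$. Let $\Sigma$ be the set of primes outside $S$ that divide $a_1\cdots a_{16}$. We have $\sum_{\fp\in\Sigma}\log\Nm\fp\ll t$, so $1+\#\Sigma\ll t/\log t$ by \eqref{eq:omega}.

Let $x\in\sX(a,T)$ lie on $C_\ell$, and choose $P$ with $k(P)=x$. Then $P\in D_\ell\cap\Gamma_M$ for $M=L(P)$, and $h(\ell)\leq t$. If $\fp\in\Sigma_M$, then $x\equiv n_i\bmod\fp$ for some $i$ by Lemma~\ref{lemma:twist}(i). Since $\ell(x)=0$, it follows that $\fp$ divides $\ell(n_i)=a_i$. Thus $\Sigma_M\subset\Sigma$, which leaves $\exp(O(t/\log t))$ possibilities for $M$.

Fix one of them and write $r$ for the rank of $\Gamma_M$ and $u=u_M$. We have $3\leq u\ll t$. By Lemma~\ref{lemma:twist}(ii) and \eqref{eq:omega}, both $r\ll t/\log t$ and $r\ll u/\log u$ hold. Proposition~\ref{prop:large} shows that there are at most $\exp(O(t/\log t))$ possible points $P$ with $|P|^2\geq c_4t$.

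For the other points we ignore the curves. By Lemma~\ref{lemma:twist}(iii), distinct points of the lattice $\Gamma_M/\mathrm{torsion}$ are at distance $\gg\sqrt u$ from each other. A comparison of volumes gives
$$\#\{P\in\Gamma_M:|P|^2<c_4t\}\ll(c_5t/u)^{r/2},$$
where we take the constant $c_5$ so large that $c_5t/u\geq2$. If $u\leq\sqrt t$, then $r\log(c_5t/u)\ll\sqrt t\log t\ll t/\log t$. If $u>\sqrt t$, then
$$r\log(c_5t/u)\ll\frac{u\log(c_5t/u)}{\log t}\ll\frac{t}{\log t}.$$
This completes the proof.
\end{proof}

We write $V=\sO_K^N$ and
$$V_0=\{\ell\in V:\ell(n_1)=\cdots=\ell(n_{16})=0\}.$$
The set of nodes is defined over $K$, so the $\sO_K$-rank $N_0$ of $V_0$ is at least $N-16$. Two forms have the same values at the nodes exactly if they are in the same coset of $V_0$. The forms with $\|\ell\|\leq T$ lie in $O(T^{d(N-N_0)})$ cosets.

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:density}}:
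We have $N_0\geq1$, so the common zero locus $Y\subset\sK$ of $V_0$ has dimension at most $1$.

First consider the good forms that vanish at a point $x\in\sK(K)$ outside $Y$. Fix a coset of $V_0$. By Proposition~\ref{prop:key}, there are $O_\eps(T^\eps)$ possibilities for $x$. For each of these, $\ell(x)=0$ is a non-trivial affine $K$-linear condition on the coset, so it holds for $O(T^{d(N_0-1)})$ forms with $\|\ell\|\leq T$. Summing over the cosets, we get $O_\eps(T^{d(N-1)+\eps})$ forms.

By Lemma~\ref{lemma:count}(iii), it now suffices to show that the remaining forms lie in a thin set. The forms that are not good lie in a proper closed subset, and so do the forms that vanish at one of finitely many given points. All but finitely many points of $Y(K)$ lie on geometrically irreducible curves $Y'\subset Y$ defined over $K$, and by assumption these have degree at least $2$. The variety
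$$\{(x,\ell)\in Y'\times\AA^N:\ell(x)=0\}$$
is a vector bundle over $Y'$, so it is irreducible. Its projection to $\AA^N$ is generically finite of degree $\deg Y'\geq2$. The image of its rational points is therefore thin.
\hfill$\square$

\section{Curves on a Kummer quartic}

In this section $K=\QQ$, and $\sK$ is a Kummer quartic $\Phi(X_0,\ldots,X_3)=0$, embedded in $\PP^{N-1}$ by the forms of degree $m\geq3$. We regard $V=\ZZ^N$ as a lattice in the space of forms of degree $m$ modulo $\Phi$. The height $H(x)$ of $x\in\sK(\QQ)$ always refers to $\PP^{N-1}$. Up to bounded factors, it is the $m$-th power of the height in $\PP^3$.

Recall that there are $16$ planes in $\PP^3$, the \emph{tropes}, whose pull-backs to $A$ are twice a translate of $\Theta$. Each meets $\sK$ in a doubled smooth conic through six nodes, and every node lies on such a conic (see \cite[Chapter~10]{birkenhakelange}). Let $U\subset\sK$ be the complement of these conics.

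\begin{lemma}\label{lemma:gauss}
There is $\eta>0$ with the following property. For $x\in U(\QQ)$, any coset of $V_0$ contains
$$O\bigl(T^{N_0-1}H(x)^{-\eta}+T^{N_0-2}\bigr)$$
forms $\ell$ with $\|\ell\|\leq T$ and $\ell(x)=0$.
\end{lemma}

\begin{proof}
We first check that the Gauss map
$$\gamma=(\partial_0\Phi:\cdots:\partial_3\Phi):U\to\PP^3$$
has finite fibres. Otherwise, some plane is tangent to $\sK$ along a curve that meets $U$. This plane pulls back to a divisor $2E+E'\in|2\Theta|$, with $E$ an irreducible curve and $E'\geq0$. The polarised surface $A$ is not a product, so $\Theta\cdot E\geq2$. Since $\Theta\cdot2\Theta=4$, we find that $E'=0$ and that $E$ is a translate of $\Theta$. The plane is then a trope, which is a contradiction. Lemma~\ref{lemma:finite} now gives $H(\gamma(x))\gg H(x)^\eta$ for some $\eta>0$.

Fix a basis of $V_0$. The forms $X_j^{m-3}\partial_i\Phi$ vanish at the nodes, so after multiplication by a fixed positive integer they lie in $V_0$. In particular, evaluation at $x$ is non-zero on $V_0$. In terms of our basis, it is proportional to a primitive vector $y\in\ZZ^{N_0}$. Taking $j$ with $X_j(x)\neq0$, we see that $\gamma(x)$ is the image of $y$ under one of four fixed integral matrices. Hence $H(y)\gg H(\gamma(x))\gg H(x)^\eta$.

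The difference of any two of the forms to be counted lies in $V_0$, has coordinates of size $O(T)$ and is orthogonal to $y$. The result follows from Lemma~\ref{lemma:count}(i).
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:asymp}}:
By Lemma~\ref{lemma:count}(ii), applied to the affine cone $\Phi=0$, we have
\begin{equation}\label{eq:points}
\#\{x\in\sK(\QQ):H(x)\leq X\}\ll X^{(9/4+\eps)/m}\ll X^{4/5}.
\end{equation}
Thus the series for $c_\sK$ converges, and its terms with $H(x)>T^{1/2}$ add up to $O(T^{-1/10})$.

Call $x\in\sK(\QQ)$ \emph{small} if $H(x)\leq T^{1/2}$. By \eqref{eq:points} there are $O(T^{2/5})$ small points. Lemma~\ref{lemma:count}(i) counts the forms that vanish at any one of them, and there are $O(T^{N-2})$ forms that vanish at any two. By inclusion and exclusion, the number of forms with $\|\ell\|\leq T$ that vanish at a small point is
$$c_\sK T^{N-1}+O(T^{N-1-1/10}).$$
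We take $T$ so large that all rational nodes are small. It remains to bound the number of forms $\ell$ that vanish at some $x\in\sK(\QQ)$ but at no small point.

\medskip
\noindent\emph{Case 1}: $\ell$ is not good. If $\ell$ vanishes at a node, then that node is not rational and $\ell$ also vanishes at a conjugate node. This leaves $O(T^{N-2})$ forms. Otherwise, $\ell$ lies on the dual variety of $\sK\subset\PP^{N-1}$. This is an irreducible proper subvariety, and by biduality it is not a hyperplane. Lemma~\ref{lemma:count}(ii) leaves $O(T^{N-3/2+\eps})$ forms.

\medskip
\noindent\emph{Case 2}: $\ell$ is good and $x\in U$. We fix a coset of $V_0$. Proposition~\ref{prop:key} leaves $O(T^\eps)$ possibilities for $x$, and we apply Lemma~\ref{lemma:gauss} to each of them. Since $H(x)>T^{1/2}$, the sum over all cosets is
$$\ll T^{N-N_0+\eps}\bigl(T^{N_0-1-\eta/2}+T^{N_0-2}\bigr)=T^{N-1-\eta/2+\eps}+T^{N-2+\eps}.$$

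\medskip
\noindent\emph{Case 3}: $\ell$ is good and $x$ lies on one of the $16$ conics. For large $T$, we only need to consider a conic with infinitely many rational points. We parametrise it by integral binary quadratic forms. Let $x$ correspond to $(s_0:s_1)$, with $s_0,s_1$ coprime integers, and put $s=\max(|s_0|,|s_1|)$. Then $s^{2m}\asymp H(x)$, so $s\gg T^{1/(4m)}$.

After a fixed scaling, restriction to the conic gives a linear map from $V$ to the integral binary forms of degree $2m$. This map has rank $2m+1$. The image $f$ of $\ell$ is non-zero, because the conic contains a node. By Gauss' Lemma,
$$f(W_0,W_1)=(s_1W_0-s_0W_1)\,g(W_0,W_1)$$
for some non-zero integral form $g$ of degree $2m-1$. The coefficients of $g$ are $O(T/s)$ by Gelfond's inequality. Hence there are $O((T/s)^{2m})$ choices for $g$, and each comes from $O(T^{N-2m-1})$ forms $\ell$. There are $O(s)$ parameters $(s_0:s_1)$ for each $s$, so the total is
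$$\ll T^{N-1}\sum_{s\gg T^{1/(4m)}}s^{1-2m}\ll T^{N-1-1/3}.$$

\medskip
For sufficiently small $\eps$, all three cases are within the stated error.
\hfill$\square$

\section{Applications to the Hasse principle}

\subsection{Local solubility}\label{sec:local}

Consider a family of intersections $C_a$ of $e-1$ hypersurfaces in $\PP^e$, whose coefficients are integral polynomials in $a\in\AA^n$. Suppose that, outside a closed subset of $\AA^n_\QQ$ of codimension at least $2$, the scheme $C_a$ is a geometrically integral curve. Let $\Delta$ be the closure of that subset in $\AA^n_\ZZ$. We use three standard facts.
\begin{itemize}
\item[(a)] We have $\#\Delta(\FF_p)\ll p^{n-2}$.
\item[(b)] There is $p_0$ such that $C_a(\QQ_p)\neq\emptyset$ whenever $p>p_0$ and $a\in\ZZ^n$ does not reduce into $\Delta(\FF_p)$.
\item[(c)] For $z\geq2$, there are $O(T^n/z+T^{n-1})$ points $a\in\ZZ^n$ with $\|a\|\leq T$ that reduce into $\Delta(\FF_p)$ for some $p>z$.
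\end{itemize}
In (b), the reduction of $C_a$ is a geometrically integral curve, because this is a constructible property. It has a smooth point over $\FF_p$ by the Lang-Weil estimate, and this point lifts by Hensel's Lemma. Statement (c) is Ekedahl's sieve, in the form given in \cite[Theorem~3.3]{bhargava:sieve}.

\medskip
\noindent\emph{Proof of Corollary~\ref{cor:hasse}}:
We follow the argument for hypersurfaces in \cite{poonenvoloch}. By a theorem of Benoist \cite{benoist}, the forms of degree $m\geq2$ that fail to cut out a geometrically integral curve on a given normal projective surface make up a closed set of codimension at least $m-1$. Since $m\geq3$, statements (a), (b) and (c) apply to the curves $C_\ell$. We enlarge $p_0$ so that $\#\Delta(\FF_p)<p^N$ for $p>p_0$.

For each place $v$, the forms in $\QQ_v^N$ whose hyperplane meets $\sK$ transversally at some smooth $\QQ_v$-point make up a non-empty open set that is stable under scaling. Thus we can ensure solubility at $\infty$ and at all $p\leq p_0$ by restricting $\ell/T$ to a box in $[-1,1]^N$ and $\ell$ to a congruence class. Let $\alpha>0$ be the density of these conditions. For any $z>p_0$, the locally soluble forms have lower density at least
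$$\alpha\prod_{p_0<p\leq z}\left(1-\frac{\#\Delta(\FF_p)}{p^N}\right)-O(1/z).$$
By (a), this is positive for large $z$. The forms that are not good have density $0$, and by Theorem~\ref{thm:asymp} so do the forms with $C_\ell(\QQ)\neq\emptyset$.
\hfill$\square$

\subsection{Plane quartics with an unramified double cover}

We return to the curves \eqref{eq:quartic} and \eqref{eq:cover}. We write $\Res(Q)$ for the resultant of $Q_1,Q_2,Q_3$. It is an absolutely irreducible integral polynomial of degree $12$. Over any field, it vanishes exactly if the three conics have a common geometric point. The group $\SL_3(\ZZ)$ acts on triples by replacing the $Q_i$ with linear combinations of them. This action preserves $\Res(Q)$, but in general it changes the curve $C_Q$.

\begin{lemma}\label{lemma:codim}
The triples $Q$ for which $Q_1Q_3-Q_2^2$ is not an absolutely irreducible quartic form lie in a closed subset of $\AA^{18}_\QQ$ of codimension at least $2$.
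\end{lemma}

\begin{proof}
Fix a non-singular $Q_1$ and a form $Q_2$ that is not a multiple of $Q_1$. Suppose that $Q_1Q_3-Q_2^2=fg$, with $f$ of degree $1$ or $2$. On the conic $Q_1=0$, the product $fg$ cuts out a divisor that does not depend on $Q_3$. Hence there are finitely many possibilities for the divisor cut out by $f$.

If $f$ is linear, this divisor determines the line $f=0$, and the restriction of $Q_3$ to that line must be $Q_2^2/Q_1$. This leaves $3$ parameters for $Q_3$. If $f$ is quadratic, then after rescaling we have $f=f_0+aQ_1$ and $g=g_0+bQ_1$ for one of finitely many pairs $(f_0,g_0)$. This leaves $2$ parameters. Thus these triples have codimension at least $3$.

The same argument works with $Q_1$ and $Q_3$ interchanged. In the remaining triples, either both $Q_1$ and $Q_3$ are singular or $Q_2$ is a multiple of one of them.
\end{proof}

Let $\Delta$ and $p_0$ be as in Section~\ref{sec:local} for the family $C_Q$. For each prime $p$, we choose an anisotropic binary quadratic form $R_p(u,v)$ over $\FF_p$.

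\begin{lemma}\label{lemma:delta}
Let $Q\in\ZZ^{18}$, let $\delta$ be a square-free integer and let $p$ be a prime.
\begin{itemize}
\item[(i)] If $D_{Q,\delta}(\QQ_p)\neq\emptyset$ and $p\mid\delta$, then $p\mid\Res(Q)$.
\item[(ii)] Suppose that, for some $\lambda\in\FF_p^*$,
$$Q\equiv\bigl(\lambda w^2,\ R_p(u,v),\ \lambda^{-1}(uw+v^2)\bigr)\bmod p.$$
Then $p\nmid\Res(Q)$ and $C_Q(\QQ_p)\neq\emptyset$. If moreover $D_{Q,\delta}(\QQ_p)\neq\emptyset$, then $\delta\lambda$ is a non-zero square modulo $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Given a point of $D_{Q,\delta}(\QQ_p)$, we scale it so that $(u,v,w)$ is a primitive vector in $\ZZ_p^3$. Then $\delta r^2$ and $\delta s^2$ are integral. Since $\delta$ is square-free, so are $r$ and $s$.

\medskip\noindent
(i): If $p\mid\delta$, then all three forms vanish at $(u:v:w)$ modulo $p$.

\medskip\noindent
(ii): A common zero of the reduced forms would have $w=v=0$ and $R_p(u,0)=0$, which is impossible. The reduction of $C_Q$ is
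$$w^2(uw+v^2)=R_p(u,v)^2.$$
It has the smooth point $(0:0:1)$, which lifts to $\QQ_p$. It has no $\FF_p$-point with $w=0$. Hence, at a point of $D_{Q,\delta}(\QQ_p)$, we have $\delta r^2\equiv\lambda w^2\not\equiv0\bmod p$.
\end{proof}

We will sieve for triples whose resultant has a bounded number of prime factors. The action of $\SL_3(\ZZ)$ then produces several curves that place incompatible conditions on $\delta$, and there are too few divisors of the resultant to serve them all. A pigeonhole argument of a similar kind is used for Thue equations in \cite{akhtaribhargava}.

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:quartics}}:
We first fix the sieve parameter. Consider a sieve by primes $p>5$ that removes a proportion $\rho(p)\leq2/p$ at $p$. By the fundamental lemma \cite[Fundamental Lemma~6.3]{iwanieckowalski}, there is an absolute constant $\beta>0$ such that the lower bound sieve of level $T^{1/4}$, applied to the primes $p\leq T^\beta$, has a main term that is at least half of the expected one.

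Put $\nu=\lfloor13/\beta\rfloor+2$ and choose distinct odd primes $q_1,\ldots,q_\nu$. By the Lang-Weil estimate and (a), we can choose $y\geq\max(5,p_0,q_1,\ldots,q_\nu)$ such that, for all $p>y$,
\begin{equation}\label{eq:rho}
\frac{\#\{Q\in\FF_p^{18}:\Res(Q)=0\}+2^\nu\#\Delta(\FF_p)}{p^{18}}\leq\frac1p+\frac1{p^{4/3}}.
\end{equation}
Let $W$ be the product of the primes up to $y$. The map $\SL_3(\ZZ)\to\SL_3(\ZZ/W\ZZ)$ is surjective. For each $e\in\{\pm1\}^\nu$ we can therefore choose $g_e\in\SL_3(\ZZ)$ such that
$$g_e\equiv\mathrm{diag}(\lambda_i,1,\lambda_i^{-1})\bmod q_i,\quad\mbox{where}\quad\left(\frac{\lambda_i}{q_i}\right)=e_i,$$
and such that $g_e$ is the identity modulo the other primes up to $y$.

The triple $Q^\infty=(vw,uw,uv)$ defines an automorphism of the open set $uvw\neq0$ of $\PP^2$. On this set, $C_{g_eQ^\infty}$ is the inverse image of a smooth conic with real points. Hence it has a smooth real point. We choose a box $\Omega\subset\RR^{18}$ around $Q^\infty$ so small that $C_{g_eQ}(\RR)\neq\emptyset$ for all $Q\in\Omega$ and all $e$. None of these choices depends on $T$.

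Now consider the integral triples $Q\in T\Omega$ with
$$Q\equiv(w^2,R_p(u,v),uw+v^2)\bmod p\quad\mbox{for all }p\leq y.$$
For $y<p\leq T^\beta$, we remove those $Q$ for which $p\mid\Res(Q)$ or for which some $g_eQ$ reduces into $\Delta(\FF_p)$. The proportion $\rho(p)$ of residue classes removed is bounded by \eqref{eq:rho}. For a square-free modulus $n\leq T^{1/4}$, counting lattice points in each class modulo $nW$ gives a remainder $O(nT^{17})$. The number of triples that survive is therefore at least
$$\frac{\vol(\Omega)T^{18}}{2W^{18}}\prod_{y<p\leq T^\beta}(1-\rho(p))-O(T^{17+1/2})\gg\frac{T^{18}}{\log T}.$$
We also discard those $Q$ for which some $g_eQ$ reduces into $\Delta(\FF_p)$ for a prime $p>T^\beta$, and those for which some $C_{g_eQ}$ is singular. The general curve $C_Q$ is smooth (see \cite{bruin}), so by (c) we lose only $O(T^{18-\beta}+T^{17})$ triples.

Let $Q$ be one of the triples that remain. All $2^\nu$ curves $C_{g_eQ}$ are smooth. They have points everywhere locally, by the choice of $\Omega$, by Lemma~\ref{lemma:delta}(ii) and by (b). Their common resultant $\Res(Q)$ is $O(T^{12})$ and has no prime factor $p\leq T^\beta$. For large $T$ it thus has at most $\nu-2$ prime factors, and hence at most $2^{\nu-1}$ square-free divisors of either sign.

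Suppose that $D_{g_eQ,\delta}$ has points everywhere locally. We can take $\delta$ to be a square-free integer. By Lemma~\ref{lemma:delta}, it divides $\Res(Q)$ and satisfies
$$\left(\frac{\delta}{q_i}\right)=e_i\qquad(i=1,\ldots,\nu).$$
In particular, $\delta$ determines $e$. There are $2^\nu$ choices for $e$, so for at least one of them no such $\delta$ exists. Any rational point of $C_{g_eQ}$ would lift to some $D_{g_eQ,\delta}$, so this curve violates the Hasse principle.

The triples $g_eQ$ obtained in this way have coefficients of size $O(T)$, and each arises from at most $2^\nu$ triples $Q$. Replacing $T$ by a constant multiple gives the theorem.
\hfill$\square$

\end{document}
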